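# Birkhoff's conjecture around the lighter primary for every mass ratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the planar circular restricted three-body problem, the regularized energy surface around the lighter primary is dynamically convex for every mass ratio and every energy below the first Lagrange value. Hence the retrograde orbit around that primary bounds a disk-like global surface of section, as Birkhoff conjectured. The proof is neither perturbative nor computer-assisted.

## 1. Introduction

Place a primary of mass $m\in(0,1)$ at $0\in\mathbb C$ and one of mass $1-m$ at $1$. In rotating coordinates a massless particle obeys
$$\frac{d^2q}{dt^2}+2i\frac{dq}{dt}=\nabla\Omega(q),\qquad \Omega=\frac{|q-(1-m)|^2}{2}+\frac m{|q|}+\frac{1-m}{|q-1|}.$$
Its energy is $E=\frac12|dq/dt|^2-\Omega$. Let $d\in(0,1)$ be the Lagrange point between the primaries. The first critical value is $E_1=-\Omega(d)$.

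For $E<E_1$ the energy surface has a component around $0$. After regularization of collisions it becomes a manifold $\mathcal M_{m,E}\cong\mathbb RP^3$, on which the flow is a reparametrized Reeb flow [AFKP].

Birkhoff [B] found a *retrograde orbit* in $\mathcal M_{m,E}$, which projects to a simple closed curve running clockwise around the primary. His conjecture of 1915 is that this orbit bounds a disk-like global surface of section. In $\mathbb RP^3$ this means a disk whose boundary covers the orbit twice, and whose interior is embedded, transverse to the flow, and met by every other orbit in forward and backward time.

Hryniewicz and Salomão [HS], building on Hofer, Wysocki and Zehnder [HWZ], showed that the conjecture follows from *dynamical convexity*: every contractible periodic orbit has Conley–Zehnder index at least $3$.

**Previous results.** Dynamical convexity, and with it the conjecture, was known in the following cases.

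- Albers, Fish, Frauenfelder, Hofer and van Koert [AFFHK] treated a sufficiently light primary, with a mass bound depending on the energy.
- Joung and van Koert [JK] gave a computer-assisted proof in a restricted range of parameters.
- Liu and Salomão treated all energies below $E_1$, around both primaries, for mass ratios sufficiently close to $1/2$ [LS1] or to $0$ [LS3]. They also treated Hill's limit problem [LS2].

Thus the whole subcritical energy range was covered only in two unspecified neighborhoods of the extreme mass ratios. Dynamical convexity is expected for all mass ratios [LS1]. We prove it for the lighter primary.

**Theorem 1.** *Let $0<m\le 1/2$ and $E<E_1$. Then $\mathcal M_{m,E}$ is dynamically convex. Consequently:*

1. *Every Birkhoff retrograde orbit in $\mathcal M_{m,E}$ binds a rational open book whose pages are disk-like global surfaces of section.*
2. *There are two periodic orbits forming a Hopf link, each binding such an open book, and one of them is not hyperbolic.*

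This applies, for instance, to satellites of the Moon at the actual Earth–Moon mass ratio. The proof also gives an explicit range around the heavier primary.

**Theorem 2.** *The same conclusions hold if $1/2<m<1$ and $E<-(6+3m+2m^2)/4$.*

We do not settle the remaining energies around the heavier primary.

**Method.** We start from the idea behind Lee's proof of fiberwise convexity for Hill's problem [Lee]. At a fixed position, the velocities of all subcritical energies fill a disk. Lee estimates a tangential Hessian as a quadratic function on that disk, after dividing out its zero at the Lagrange point.

We apply this scheme to the second variation of the action along translations and dilations of the Levi-Civita plane. Along a closed orbit we may add total derivatives to the integrand, so the energy surface need not be convex. To control all masses at once, we write the potential as one square minus a sum of squares.

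## 2. The regularized Hamiltonian

Until Section 6 we assume $m\le1/2$ and $E<E_1$. On $(0,1)$ the function $\Omega$ is strictly convex, and its derivative at $1/2$ is $7(\frac12-m)\ge0$. Hence $d\le 1/2$. Put
$$\omega^2=\frac{d^3}{m},\qquad \varepsilon=(1-m)\omega^2,\qquad \nu=\frac{2\varepsilon}{(1-d)^2}.$$
We use the scaled Levi-Civita variables
$$q=d\,z^2,\qquad z=\sqrt r\,e^{i\varphi},\qquad dt=2\omega r\,ds,$$
and write $\delta=d\cdot r$. Dots denote $s$-derivatives and primes denote $r$-derivatives. Subscripts as in $F_b$, $F_{bb}$ denote directional derivatives in the $z$-plane, and $a\cdot b=\operatorname{Re}(a\bar b)$.

The equations of motion become
$$\ddot z+4i\omega r\dot z=\tfrac12\nabla F,\qquad |\dot z|^2=F,\qquad F=\frac{2d}{m}\,r\,(\Omega+E).$$
This is the flow on the zero level of
$$K(z,w)=\tfrac12|w-M(z)|^2-\tfrac12F(z),\qquad M(z)=i\omega rz.$$

Expand $1/|q-1|$ in Legendre polynomials $P_l$. The terms of $\Omega$ linear in $q$ cancel, and for $r\le1$ we get
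$$F=F_0(r)-\kappa r-\Psi,\qquad \kappa=\frac{2d}{m}(E_1-E)>0, \tag{1}$$
where
$$F_0=2-Cr+\omega^2r^3+\frac{2\varepsilon r^3}{1-\delta},$$
$$\Psi=\sum_{l\ge2}\Psi_l,\qquad \Psi_l=2\varepsilon d^{l-2}r^{l+1}\bigl(1-P_l(\cos2\varphi)\bigr)\ge0.$$
Here $C$ is a constant. Since $z=1$ is the Lagrange point, $F_0(1)=F_0'(1)=0$. Together with $\omega^2=\varepsilon+d^3$, this gives
$$\omega^2=1-\nu\Bigl(1-\frac d2\Bigr),\qquad C=3\omega^2+\nu(3-2d),\qquad \nu=\frac{2(1-d^3)}{3-3d+d^2}.$$
Dividing out the double zero, we obtain
$$F_0=(1-r)^2h,\qquad h=2+\omega^2r+\frac{\nu r}{1-\delta}.$$
For $0<r<1$ define
$$A=-F_0',\qquad p=\frac{F_0}{rA},\qquad \eta=\frac{\omega\sqrt{rF_0}}{A}.$$

**Lemma 3.** *For $0<r<1$:*

*(i)* $\dfrac{4h}{3-r}\le\dfrac A{1-r}\le2h$, *and so* $\dfrac{1-r}{2r}\le p\le\dfrac{(1-r)(3-r)}{4r}$.

*(ii)* $\eta^2\le\dfrac{r(3-r)}{36(1+r)}\le\dfrac1{36}$.

*(iii)* $h(1-\delta)^4\ge2\varepsilon\min(2+r,\,4-3r)$.

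*Proof.* We have $6/(9-5d)\le\nu\le1$. These two inequalities are equivalent to $4-3d-9d^2+5d^3\ge0$ and $(1-2d)(1-d-d^2)\ge0$, which hold for $0<d\le1/2$. It follows that
$$\omega^2\le\frac{3-2d}{9-5d}\le\frac13,\qquad C-9\omega^2=\nu(9-5d)-6\ge0.$$

(i) We have $A/(1-r)=2h-(1-r)h'$ and $h'>0$. So it suffices to show $(3-r)h'\le2h$. Since $\delta\le r/2$,
$$\frac{3-3r+2\delta r}{(1-\delta)^2}\le3+\frac{r^2}{(2-r)^2}\le3+r.$$
Therefore
$$2h-(3-r)h'=4-3\omega^2(1-r)-\nu\,\frac{3-3r+2\delta r}{(1-\delta)^2}\ge0.$$

(ii) The power series $C-A$ has nonnegative coefficients, is divisible by $r^2$, and equals $C$ at $r=1$. Hence $A\ge C(1-r^2)\ge9\omega^2(1-r^2)$. With (i),
$$\eta^2=\omega^2r\,\frac{(1-r)h}{A}\,\frac{1-r}{A}\le\frac{r(3-r)}{36(1+r)}.$$
Finally, $1+r-r(3-r)=(1-r)^2\ge0$.

(iii) Use $\nu\le1$ and $1-\delta=(1-d)+d(1-r)$ to get
$$\frac{h(1-\delta)^4}{2\varepsilon}\ge(2+r-2\delta)\frac{(1-\delta)^3}{(1-d)^2}\ge(2+r-2\delta)(1+2d-3\delta).$$
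For fixed $r$, the right side is a product of two positive affine functions of $d\in[0,\frac12]$. It is log-concave, so its minimum is at an endpoint. The endpoint values are $2+r$ and $4-3r$. ∎

Let $\Sigma=K^{-1}(0)\cap\{|z|<1\}$. It is compact, because $F<0$ on $|z|=1$ by (1). On $\Sigma$ put
$$x=z\cdot\dot z,\qquad j=(iz)\cdot\dot z,\qquad \Lambda=F-r\partial_rF-\tfrac43\omega rj.$$
Then $x^2+j^2=rF\le rF_0$, so $\omega|j|\le A/6$ by Lemma 3(ii). From (1),
$$F-r\partial_rF\ge F_0+rA,\qquad F+r\partial_rF\le F_0-rA-\sum_l(l+2)\Psi_l. \tag{2}$$
In particular, for $r>0$,
$$\Lambda\ge rA\,(p+7/9)>0. \tag{3}$$
The radial derivative of $K$ on $\Sigma$ is
$$w\cdot\dot z-z\cdot\dot w=F-r\partial_rF-2\omega rj\ge F_0+\tfrac23rA>0. \tag{4}$$
As $K(0)=-1$, the hypersurface $\Sigma$ is a star-shaped sphere in $\mathbb R^4$. It carries the contact form $\frac12(w\cdot dz-z\cdot dw)$, and $\mathcal M_{m,E}=\Sigma/\pm1$. We must show that every periodic orbit on $\Sigma$ has index at least $3$.

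## 3. An index criterion

Let $S(s)$ be a $T$-periodic family of quadratic forms in $(\xi,\zeta)\in\mathbb R^n\times\mathbb R^n$. Let $i(S)$ be the lower semicontinuous Conley–Zehnder index of the linear flow of the Hamiltonian $S/2$ on $[0,T]$. For $n=1$ this is the index $\mu_{CZ}$ of [HWZ]. We use the following standard facts [Lo].

- The index is additive under direct sums, and is unchanged by a contractible loop of symplectic changes of frame.
- A path of shears of the plane fixing a given vector has index $-1$ or $0$.
- **Index theorem** ([D], [AL], [Lo, §7.3]). If $S$ is positive definite in $\zeta$, then $i(S)$ equals the Morse index, on $T$-periodic $W^{1,2}$ functions $\xi$, of
$$Q_S(\xi)=\int_0^T\max_\zeta\bigl(2\zeta\cdot\dot\xi-S(\xi,\zeta)\bigr)\,ds.$$
No nondegeneracy is required.

Where $F>0$, define
$$G(b)=\frac{F_b^2}{4F}-\frac{F_{bb}}2.$$
This is the non-magnetic part of the tangential Hessian of $K$.

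**Proposition 4.** *Let $f(r)$ be smooth on $[0,1]$, and put $v=fx\,\dot z+\frac43\omega j\,z$. Suppose that*
$$I:=G(b)-4\omega j-\frac{d}{ds}(fx)-\frac{|v|^2}{\Lambda}>0 \tag{5}$$
*for all unit vectors $b$, at all points of $\Sigma$ with $z\ne0$ and $F>0$. Then every periodic orbit $\gamma$ on $\Sigma$ has $\mu_{CZ}(\gamma)\ge3$.*

*Proof.* **Step 1: three negative directions.** Along $\gamma$, let $S_N=D^2K+N(DK)^2$ with $N>0$. Explicitly,
$$S_N=|\zeta-M_\xi|^2-M_{\xi\xi}\cdot\dot z-\tfrac12F_{\xi\xi}+N\bigl(\dot z\cdot(\zeta-M_\xi)-\tfrac12F_\xi\bigr)^2.$$
The integrand of $Q_{S_N}$ is therefore
$$\mathcal L_N=|\dot\xi|^2+2M_\xi\cdot\dot\xi+M_{\xi\xi}\cdot\dot z+\tfrac12F_{\xi\xi}-\frac{(\dot z\cdot\dot\xi-\frac12F_\xi)^2}{F+1/N}.$$
Take $\xi=b(s)=b_0+\tau z(s)$, with constants $(b_0,\tau)\in\mathbb C\times\mathbb R$. These functions form a three-dimensional space, and $\dot b=\tau\dot z$. Hamilton's equations give $\dot w\cdot b=\frac12F_b+M_b\cdot\dot z$. So wherever $F>0$, the integrand decreases as $N\to\infty$ to
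$$\mathcal L_\infty=2\tau\,\dot w\cdot b+M_{bb}\cdot\dot z-G(b).$$

Consider the periodic function
$$B=fx|b|^2-\omega\operatorname{Re}(i\bar z^2b^2)-\tfrac23\tau\,M\cdot b-2\tau\,w\cdot b+\tau^2\,w\cdot z.$$
We use the equality in (4) and the identities
$$M_{bb}\cdot\dot z=4\omega j|b|^2+2\omega\operatorname{Re}(i\bar z\dot{\bar z}b^2),\qquad i\omega z^2\dot{\bar z}-\tfrac13\dot M=\tfrac43\omega jz,\qquad M\cdot\dot z=\omega rj.$$
They give
$$-(\mathcal L_\infty+\dot B)=G(b)-\Bigl(4\omega j+\frac d{ds}(fx)\Bigr)|b|^2-2\tau\,v\cdot b+\Lambda\tau^2.$$
By (3) and (5), the right side is positive definite in $(b,\tau)$ whenever $z\neq0$ and $\dot z\ne0$.

The excluded times are isolated. If $z=0$, then $|\dot z|^2=2$. If $\dot z=0$, then $\ddot z=\frac12\nabla F\ne0$, since $\partial_rF<0$ by (1).

By monotone convergence, for each $(b_0,\tau)\ne0$ we have $Q_{S_N}(b)<0$ for large $N$. By compactness of the unit sphere, there is a single $N_0$ for which $Q_{S_{N_0}}$ is negative definite on our three-dimensional space.

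**Step 2: comparison with the transverse index.** Let $H$ be the function homogeneous of degree $2$ with $H^{-1}(1)=\Sigma$. Near $\Sigma$ write $H-1=\chi K$ with $\chi>0$, and put $\ell=D\chi/\chi$. In the time $s$, the linearized flow of $H$ is generated by the form $D^2K+2\ell\,DK$. For $N>N_0$,
$$\widetilde S_N:=D^2K+2\ell\,DK+N(DK)^2\ \ge\ S_{N_0}-\frac{\ell^2}{N-N_0}.$$
So for large $N$, the form $\widetilde S_N$ is positive definite in $\zeta$, and $Q_{\widetilde S_N}$ is negative definite on the same three-dimensional space. The index theorem gives $i(\widetilde S_N)\ge3$.

The linearized flow of $H$ preserves the contact plane, the Hamiltonian field $X_H$ and the radial field $Y_0=\frac12(z,w)$. The term $N(DK)^2$ adds $N\,DK(\cdot)X_K$ to the linearized equation. This vanishes on $T\Sigma$ and sends $Y_0$ to a multiple of $X_H$. Hence the flow of $\widetilde S_N$ is the direct sum of the transverse linearized Reeb flow and a path of shears.

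The fields $Y_0,X_H$ and a global symplectic frame of the contact structure form a frame on the simply connected space $\Sigma$. Passing to this frame does not change the index. Thus $3\le i(\widetilde S_N)\le\mu_{CZ}(\gamma)$. ∎

## 4. A lower bound for the tangential Hessian

The generating function $(1-te^{i\vartheta})^{-1/2}(1-te^{-i\vartheta})^{-1/2}$ shows that $P_l(\cos\vartheta)$ is a convex combination of the functions $\cos k\vartheta$, $0\le k\le l$. Therefore
$$\Psi_l=\sum_{k=1}^lZ_{lk}^2,\qquad Z_{lk}=\gamma_{lk}|z|^{l+1}\sin k\varphi,$$
with real constants $\gamma_{lk}$. Comparing terms of order $\varphi^2$ gives
$$\sum_kk^2\gamma_{lk}^2=2\varepsilon d^{l-2}\,l(l+1). \tag{6}$$
All series below converge geometrically, since $\delta\le1/2$. Write $b_\parallel$ and $b_\perp$ for the components of $b$ along $z/|z|$ and $iz/|z|$.

**Lemma 5.** *If $0<r<1$, $F>0$ and $|b|=1$, then*
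$$G(b)\ge A+R\,b_\parallel^2+\sum_{l,k}Z_{lk}(Z_{lk})_{bb},\qquad R:=4\varepsilon r(1-r)\Bigl(1+\frac2{(1-\delta)^4}\Bigr).$$

*Proof.* Put $W=\sqrt{F_0}$. Let $Z$ be the vector whose components are all the $Z_{lk}$ and the two linear functions $\sqrt\kappa\operatorname{Re}z$, $\sqrt\kappa\operatorname{Im}z$. Then $F=W^2-|Z|^2>0$. The reverse Cauchy–Schwarz inequality for a Lorentz form (Aczél's inequality) gives
$$\frac{F_b^2}{4F}=\frac{(WW_b-Z\cdot Z_b)^2}{W^2-|Z|^2}\ge W_b^2-|Z_b|^2.$$
Hence $G(b)\ge-WW_{bb}+Z\cdot Z_{bb}$.

Next, $-WW_{bb}=A-4rWW''b_\parallel^2$. From $W=(1-r)\sqrt h$,
$$-WW''\ge(1-r)\Bigl(h'-\frac{1-r}2h''\Bigr)=(1-r)\Bigl(\omega^2+\frac{2\varepsilon}{(1-d)(1-\delta)^3}\Bigr).$$
Now use $\omega^2\ge\varepsilon$ and $1-d\le1-\delta$. ∎

Define positive numbers $\alpha_l,\beta_l$ by
$$\beta_l^2=(l-1)(l-\tfrac23),\qquad \alpha_l\beta_l=l^2.$$

**Lemma 6.** *For $N>0$ and $|b|=1$,*
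$$\sum_kZ_{lk}(Z_{lk})_{bb}+\frac{N\Psi_l}{r}\ \ge\ -\frac{\varepsilon r^2}{2N}\,l(l+1)\delta^{l-2}\bigl(\alpha_l^2b_\parallel^2+\beta_l^2b_\perp^2\bigr).$$

*Proof.* Put $\sigma=|\sin k\varphi|$. In polar coordinates, $Z_{lk}(Z_{lk})_{bb}=\gamma_{lk}^2r^lJ$, where
$$J=l(l+1)\sigma^2b_\parallel^2\pm2lk\,\sigma\sqrt{1-\sigma^2}\,b_\parallel b_\perp-(k^2-l-1)\sigma^2b_\perp^2.$$
We claim that $J\ge-k\sigma(\alpha_lb_\parallel^2+\beta_lb_\perp^2)$. It suffices to show that the matrix
$$\begin{pmatrix}k\alpha_l+l(l+1)\sigma&\pm lk\sqrt{1-\sigma^2}\\ \pm lk\sqrt{1-\sigma^2}&k\beta_l-(k^2-l-1)\sigma\end{pmatrix}$$
is positive semidefinite. Let $\theta=1-l^{-2}$. Since $k\le l$ and $\beta_l\ge l-1$,
$$\frac{l(l+1)}{k\alpha_l}\ge\theta,\qquad \frac{k^2-l-1}{k\beta_l}\le\frac{l^2-l-1}{l(l-1)}\le\theta.$$
So the diagonal entries are at least $k\alpha_l(1+\theta\sigma)$ and $k\beta_l(1-\theta\sigma)$. These are positive, and their product is at least $k^2l^2(1-\sigma^2)$. This proves the claim.

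Now apply $N\sigma^2-ky\sigma\ge-k^2y^2/(4N)$ with $y=\alpha_l$ and $y=\beta_l$, and sum over $k$ using (6). ∎

## 5. The pointwise inequality

We verify (5) with
$$f=\frac8D,\qquad D=15-13r.$$
Put $g=rf$ and $u=1/(1+g)$. Thus $u=D/(5(3-r))$, and Lemma 3(i) gives
$$ugp\le\frac25(1-r),\qquad up\le\frac{D(1-r)}{20r},\qquad \frac uA\le\frac{D}{20h(1-r)}. \tag{7}$$

### 5.1. Reduction to the velocity disk

Write $x=\sqrt{rF_0}\,X$ and $j=\sqrt{rF_0}\,Y$. By (1), at every subcritical energy,
$$X^2+Y^2+\Psi/F_0\le1. \tag{8}$$
The equations of motion give
$$\frac d{ds}(fx)=f\,(F+r\partial_rF+4\omega rj)+2f'x^2.$$
From $|a+b|^2\le2|a|^2+2|b|^2$ and $|\dot z|^2\le F_0$ we get
$$|v|^2\le rA^2\bigl(2g^2p^2X^2+\tfrac{32}9\eta^2Y^2\bigr).$$
Insert these two relations, (2), (3) and Lemma 5 into the definition of $I$. Multiply by $u/A$, and add the quantity $\frac9{20}(X^2+Y^2+\Psi/F_0-1)$, which is nonpositive by (8). The result is
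$$\frac uA\,I\ \ge\ \frac{11}{20}-ugp+\Bigl(\frac9{20}-c_1\Bigr)X^2+\Bigl(\frac9{20}-c_2\Bigr)Y^2-4\eta Y+\frac uA\,\mathcal T, \tag{9}$$
where
$$c_1=ugp\Bigl(\frac{26r}D+\frac{2gp}{p+7/9}\Bigr),\qquad c_2=\frac{32}9\,\frac{u\eta^2}{p+7/9},$$
and
$$\mathcal T=Rb_\parallel^2+\sum_l\Bigl(\sum_kZ_{lk}(Z_{lk})_{bb}+\frac{N_l\Psi_l}r\Bigr),\qquad N_l=n+g(l+2),\qquad n=\frac9{20up}.$$

### 5.2. The velocity terms

Lemma 3(i) gives $rp\le\frac79(1-r)$, that is, $p/(p+7/9)\le1-r$. With $t=1-r$ and (7),
$$c_1\le\frac{4t(1-t)(13+8t)}{5(2+13t)}\le\frac9{20}.$$
The last inequality holds because
$$9(2+13t)-16t(1-t)(13+8t)=8t(4t-1)^2+9(2-11t+16t^2)>0.$$

The lower bound for $p$ gives
$$\frac u{p+7/9}\le\frac{18rD}{5(3-r)(9+5r)}\le\frac35.$$
Here the second inequality is $73r^2-84r+27\ge0$, and this quadratic has negative discriminant. Hence $c_2\le8/135$ and $\frac9{20}-c_2\ge\frac7{18}$.

Finally, $\frac7{18}Y^2-4\eta Y\ge-\frac{72}7\eta^2$. By (7) and Lemma 3(ii), inequality (9) yields
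$$\frac uA\,I\ge L(r)+\frac uA\,\mathcal T,\qquad L(r):=\frac3{20}+\frac{2r}5-\frac27\cdot\frac{r(3-r)}{1+r}. \tag{10}$$

### 5.3. The tidal terms

By Lemma 6,
$$\mathcal T\ge Rb_\parallel^2-\frac{\varepsilon r^2}2\sum_{l\ge2}l(l+1)\delta^{l-2}\,\frac{\beta_l^2+(\alpha_l^2-\beta_l^2)b_\parallel^2}{N_l}. \tag{11}$$
Put $\pi_l=(l-1)l(l+1)\delta^{l-2}$. Then
$$\sum_{l\ge2}\pi_l=\frac6{(1-\delta)^4},\qquad \sum_{l\ge2}(l+2)\pi_l=\frac{24}{(1-\delta)^5}.$$
By (7), $n\ge9r/(D(1-r))$. Using also $\delta\le r/2$, we obtain
$$N_l\ge n+4g\ge\frac{r(41-32r)}{D(1-r)}\ge\frac{8r}{3(1-r)},\qquad n(1-\delta)+4g\ge\frac{r(82-73r)}{2D(1-r)}. \tag{12}$$

*The coefficient of $b_\parallel^2$ in (11) is nonnegative.* We have
$$\alpha_l^2-\beta_l^2=\frac{5l-2}3\Bigl(1+\frac{l^2}{\beta_l^2}\Bigr).$$
For $l=2$ this equals $\frac{64}9+\frac{32}9$. For $l\ge3$ we have $l^2/\beta_l^2<2$, so it is at most $5l-2\le\frac{64}9(l-1)$. By (12), the amount subtracted from $R$ is at most
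$$\frac{\varepsilon r^2}2\cdot\frac{3(1-r)}{8r}\Bigl(\frac{64}9\cdot\frac6{(1-\delta)^4}+\frac{32}9\cdot6\Bigr)=R.$$

*The remaining sum.* The function $y\mapsto(y-\frac83)/(n+gy)$ is concave for $y>0$. The mean of $y=l+2$ with weights $\pi_l$ is $4/(1-\delta)$. Jensen's inequality gives
$$-\mathcal T\le\frac{\varepsilon r^2}2\sum_l\pi_l\,\frac{l-\frac23}{N_l}\le\frac{4\varepsilon r^2(1+2\delta)}{(1-\delta)^4\bigl(n(1-\delta)+4g\bigr)}.$$
Now use $2\delta\le r$, (7), (12) and Lemma 3(iii). We find
$$-\frac uA\,\mathcal T\le U(r):=\frac{r(1+r)(15-13r)^2}{5(82-73r)\min(2+r,\,4-3r)}. \tag{13}$$

Both the mass and the energy have now been eliminated. By (10) and (13), it remains to prove $U<L$ on $[0,1]$.

### 5.4. The final inequality

**For $0\le r\le\frac12$** we show $U\le r(3-2r)/10<L$. The first inequality follows from
$$(3-2r)(2+r)(82-73r)-2(1+r)D^2=42-190r+351r^2-192r^3\ge42-190r+255r^2.$$
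For the second, note that $r(3-r)/(1+r)\le(4+7r)/9$, which is equivalent to $(1-2r)^2\ge0$. Hence
$$L-\frac{r(3-2r)}{10}\ge\frac{29-154r+252r^2}{1260}.$$
Both quadratics are positive, since $190^2<4\cdot42\cdot255$ and $154^2<4\cdot29\cdot252$.

**For $\frac12\le r\le1$** we show $U\le21r/100<L$. With $t=1-r$,
$$21(82-73r)(4-3r)-20(1+r)D^2=29+t\,(100-1121t+3380t^2),$$
and
$$L-\frac{21r}{100}=\frac{105-362r+333r^2}{700(1+r)}.$$
Both quadratics are positive, since $1121^2<4\cdot100\cdot3380$ and $362^2<4\cdot105\cdot333$.

This proves (5).

## 6. Proofs of the theorems

**Proof of Theorem 1.** By Proposition 4 and Section 5, every periodic orbit on $\Sigma$ has index at least $3$. Contractible periodic orbits of $\mathcal M_{m,E}=\Sigma/\pm1$ lift to periodic orbits on $\Sigma$. So $\mathcal M_{m,E}$ is dynamically convex.

Hryniewicz and Salomão [HS, Corollaries 1.8 and 1.9] prove the following for every dynamically convex contact form on $\mathbb RP^3$, degenerate or not.

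- Every $2$-unknotted periodic orbit with self-linking number $-1/2$ binds a rational open book whose pages are disk-like global surfaces of section.
- There are two such orbits forming a Hopf link, one of which is not hyperbolic.

Birkhoff's retrograde orbits are $2$-unknotted with self-linking number $-1/2$ [HS, §1.3.1]. This does not depend on which contact primitive of the symplectic form is used. Indeed, any two are joined by a segment of contact forms to which the orbit stays transverse. Both assertions follow. ∎

**Proof of Theorem 2.** Let $m>1/2$. Make the change of variables of Section 2 with $1/2$ in place of $d$. The resulting coefficients are
$$\tilde\omega^2=\frac1{8m}\le\frac14,\qquad \tilde\varepsilon=\frac{1-m}{8m}\le\frac18.$$
Let $F_0$ and $\Psi$ be the functions of the equal-mass problem, for which $\omega^2=\frac14$, $\varepsilon=\frac18$ and $C=\frac{11}4$. Then
$$F=F_0-\kappa r-8\tilde\varepsilon\,\Psi-\Theta,$$
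where
$$\kappa=-\frac1m\Bigl(E+\frac{6+3m+2m^2}4\Bigr)>0,\qquad \Theta=\Bigl(\frac14-\tilde\omega^2\Bigr)r^3+\Bigl(\frac18-\tilde\varepsilon\Bigr)\frac{2r^3}{1-r/2}.$$

The function $\Theta$ is a sum of squares of nonnegative convex functions of the form $\mathrm{const}\cdot|z|^k$ with $k\ge3$. Add these to the vector $Z$ in Lemma 5. They contribute nonnegatively to $Z\cdot Z_{bb}$. Also $r\Theta'\ge\Theta\ge0$. So (2), (8) and Lemma 5 hold with $8\tilde\varepsilon\Psi_l$ in place of $\Psi_l$.

Replace $\omega$ by $\tilde\omega$ in $M$, $\Lambda$, $v$, $I$ and $\eta$. This only decreases $\eta$. The negative terms in (11) are multiplied by $8\tilde\varepsilon\le1$. Hence (3), (4), (10) and (13) remain valid, and the proof of Theorem 1 applies. ∎
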